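\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\CC}{{\mathbb{C}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The genus of disjoint Seifert surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For arbitrarily large $n$ we construct a two-component boundary link with
$4n+18$ crossings whose components are unknotted, but bound disjoint Seifert
surfaces only if both surfaces have genus at least $2^n$. An exponential lower
bound persists throughout its concordance class. Conversely, exponential genus
always suffices for two components, and recognizing two-component boundary
links is in NP.
\end{abstract}

\maketitle

\section{Introduction.}
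Let $L$ be a two-component link in $S^3$, drawn with $c$ crossings. Suppose
that $L$ is a {\em boundary link}, meaning that its components bound disjoint
Seifert surfaces. Taken alone, each component bounds a surface of genus at
most $c/2$, by Seifert's algorithm. How much genus does it cost to make the
two surfaces disjoint? Theorems~\ref{lower} and~\ref{upper} below show that
the answer, in the worst case, is $2^{\Theta(c)}$. The lower bound comes from
boundary links $L_n$, $n = 1,3,7,15,\dots$, that behave as follows.
\begin{itemize}
\item The link $L_n$ has a diagram with $4n+18$ crossings, and each of its
components bounds a disk.
\item In any pair of disjoint Seifert surfaces for $L_n$, both surfaces have
genus at least $2^n$.
\item Disjoint Seifert surfaces for any link concordant to $L_n$ have total
genus at least $2^{n-3}$.
\end{itemize}

The question bears on the problem of recognizing boundary links. Normal
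surface theory places the recognition of unknots and split links in NP, because
a spanning disk or splitting sphere can be found among the fundamental
surfaces \cite{HLP}. That reasoning does not carry over to a pair of disjoint
Seifert surfaces, since a summand of such a pair need not again be a pair.
There is an algebraic alternative. By work of Smythe \cite{Sm} and
Guti\'errez \cite{Gu}, being a boundary link amounts to the solvability of a
system of equations in a free group, and this is decidable by Makanin's
theorem \cite{Ma}. The general theory of such equations gives an algorithm that
runs in polynomial space, and a doubly exponential bound on the length of a
shortest solution, and hence on the genus; see \cite{DJP}.

For two components we replace this by a singly exponential bound, and deduce
that the recognition problem is in NP. The links $L_n$ show that no further
reduction is possible apart from the base of the exponential. They also show
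that the surfaces serving as a certificate must be given in compressed form.

The closest earlier lower bound that we know is that of Livingston and Van Cott
\cite{LV}, who computed the least genus of disjoint Seifert surfaces for the
iterated Bing doubles of a knot. For a fixed knot, the total genus in their
examples is quadratic in the number of components, and so at most quadratic in
the number of crossings. Our examples start from a braid followed by its
inverse, a device that Hass, Snoeyink and Thurston \cite{HST} used to force
every spanning disk of an unknot to meet a line exponentially often. The
statement about concordance uses signature invariants studied by Levine
\cite{Le} and Friedl \cite{Fr}. The upper bound comes from counting
representations into $SL_2(\CC)$ with B\'ezout's theorem.

Links are ordered and oriented, Seifert surfaces are connected and oriented,
and concordances are smooth. We write $E(L)$ for the exterior of a link $L$,
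and $M(L)$ for the result of zero-framed surgery on it.

\section{Construction of $L_n$}
\label{construction}

Let $\sigma_1,\sigma_2,\sigma_3$ generate the braid group on four strands.
Braid words are read from top to bottom, and in $\sigma_i$ the strand starting
in position $i$ passes over its right-hand neighbor. For $n$ of the form
$2^k-1$, $k \ge 1$, define
$$
\beta_1 = \sigma_2^2, \qquad
\beta_{2n+1} = \beta_n \, \sigma_1^2 \, \beta_n^{-1} .
$$
Then $\beta_n$ is a pure braid, written as a word of length $2n$.

Draw the braid $\beta_n \beta_n^{-1}$ without canceling anything. At the top,
and again at the bottom, join the first endpoint to the second and the third
to the fourth. The result is a diagram, with $4n$ crossings, of the trivial
link $U = U_1 \cup U_2$. Here $U_1$ contains the first two strands. The group
$\pi_1 E(U)$ is the free group $F = \langle x,y \rangle$, where $x$ and $y$
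are meridians of the top arcs of $U_1$ and $U_2$.

At the level between $\beta_n$ and $\beta_n^{-1}$, let $B$ be a round circle
enclosing the first two strands. Both of them belong to $U_1$. We form $L_n$
by tying this pair of strands, with framing zero, into a trefoil $J$.

Equivalently, $E(L_n)$ is obtained from $E(U)$ by removing a tubular
neighborhood of $B$ and gluing in $E(J)$. The meridian $\mu$ of $J$ is matched
with the longitude of $B$, and the longitude of $J$ with the meridian of $B$.
There is a degree one map from $E(J)$ to a solid torus that is a homeomorphism
on the boundary. Extending it by the identity, we get an epimorphism
$$
\theta_n : \pi_1 E(L_n) \to \pi_1 E(U) = F
$$
that takes meridians of the link to meridians, and takes $\mu$ to the class of
$B$.

We can now state our results.

\begin{theorem}
\label{lower}
Let $n = 2^k-1$ with $k \ge 1$.
\begin{enumerate}
\item $L_n$ is a boundary link with unknotted components.
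\item $L_n$ has a diagram with $4n+18$ crossings.
\item If $S_1$ and $S_2$ are disjoint Seifert surfaces for the components of
$L_n$, then each has genus at least $2^n$.
\item If the components of a link concordant to $L_n$ bound disjoint Seifert
surfaces of total genus $g$, then $g \ge 2^{n-3}$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{upper}
There is a constant $C$ such that the components of every two-component
boundary link with a $c$-crossing diagram bound disjoint Seifert surfaces of
total genus at most $C^c$. The problem of deciding whether a two-component
link diagram represents a boundary link is in NP.
\end{theorem}

In \S\ref{free} we show that $\mu$ is sent to a long word by any homomorphism
that comes from a pair of Seifert surfaces. In \S\ref{signature} we detect
this length with a signature function. Theorem~\ref{lower} is proved in
\S\ref{genus}, and Theorem~\ref{upper} in \S\ref{bound}.

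\section{Homomorphisms to the free group}
\label{free}

Let $L$ be a two-component link. Call a homomorphism $\pi_1 E(L) \to F$
{\em meridional} if it sends meridians of the first component to conjugates of
$x$, and meridians of the second to conjugates of $y$. Disjoint Seifert
surfaces $S_1,S_2$ determine one: follow a loop, and record $x^{\pm1}$ or
$y^{\pm1}$ each time it crosses $S_1$ or $S_2$. This homomorphism is onto,
since the complement of $S_1 \cup S_2$ is connected.

The following standard fact is a special case of Stallings' theorem \cite{St}.

\begin{lemma}
\label{factor}
Suppose that $H_1(G) \cong \ZZ^2$ and that $\theta: G \to F$ is onto. Then
every homomorphism from $G$ to a nilpotent group, or to $F$, factors through
$\theta$.
\end{lemma}
{\bf Proof:}
Let $s: F \to G$ be a section of $\theta$, and let $G_j$ and $F_j$ denote the
terms of the lower central series. The elements $s(x)$ and $s(y)$ generate
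$H_1(G)$, so they generate the nilpotent group $G/G_j$. Thus $s$ induces a
surjection $F/F_j \to G/G_j$, and $\theta$ induces a left inverse for it. Both
maps are therefore isomorphisms, and $\ker\theta \subset G_j$ for all $j$. This
proves the lemma for nilpotent targets. It follows for $F$ because
$\bigcap F_j = 1$.
\qed

\medskip
In particular, two meridional epimorphisms differ by an automorphism of $F$
that acts trivially on $H_1(F)$. By a theorem of Nielsen, such an automorphism
of a free group of rank two is inner. So a two-component boundary link has just
one meridional epimorphism, up to conjugation.

We measure words by letting them act on the line. For $a \in \ZZ$ let $r_a$ be
the reflection $t \mapsto 2a-t$ of $\RR$. Then $r_a r_b r_a = r_{2a-b}$, and
$r_a r_b$ is translation by $2(a-b)$. Let $D = \langle r_0,r_1 \rangle$ be the
infinite dihedral group, and define $\delta: F \to D$ by $\delta(x) = r_0$ and
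$\delta(y) = r_1$.

\begin{lemma}
\label{translation}
The element $\delta\theta_n(\mu)$ is a translation by $\pm 2^{n+1}$.
\end{lemma}
{\bf Proof:}
Each Wirtinger generator of the diagram of $U$ is sent by $\delta$ to a
reflection $r_a$. Label its arc with $a$. At the top the four strands have
labels $(a_1,a_2,a_3,a_4) = (0,0,1,1)$. Passing down through $\sigma_i$
replaces $(a_i,a_{i+1})$ by $(2a_i - a_{i+1}, a_i)$. In terms of
$p = a_2-a_1$ and $q = a_3-a_2$, the generators act linearly:
$$
\sigma_1 : (p,q) \mapsto (p,\, p+q), \qquad
\sigma_2 : (p,q) \mapsto (p-q,\, q).
$$
Let $A \in SL_2(\ZZ)$ be the action of $\beta_n$, and let $p_n$ be the first
coordinate of $A(0,1)$. The loop $B$ encloses the first two strands, so
$\delta$ sends it to a translation by $\pm 2p_n$.

We have $p_1 = -2$. The first coordinate of $A^{-1}(0,1)$ is $-p_n$, because
$\det A = 1$. The braid $\sigma_1^2$ adds $(0,2p_n)$ to $A(0,1)$, so
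$\beta_{2n+1}$ takes $(0,1)$ to
$$
(0,1) + 2p_n A^{-1}(0,1).
$$
Hence $p_{2n+1} = -2p_n^2$, and $p_n = -2^n$ by induction.
\qed

\begin{corollary}
\label{letters}
Let $\theta: \pi_1 E(L_n) \to F$ be meridional. Every word that represents a
conjugate of $\theta(\mu)^{\pm1}$ has at least $2^n$ letters $x^{\pm1}$ and at
least $2^n$ letters $y^{\pm1}$.
\end{corollary}
{\bf Proof:}
By Lemma~\ref{factor}, $\theta = \psi\theta_n$ for an endomorphism $\psi$ of
$F$, and $\psi$ sends each of $x,y$ to a conjugate of itself. So
$\delta\psi(x) = r_a$ with $a$ even, and $\delta\psi(y) = r_b$ with $b$ odd.
The affine map $t \mapsto a+(b-a)t$ conjugates $\delta$ to $\delta\psi$. By
Lemma~\ref{translation}, $\delta$ sends our word to a translation by
$\pm 2^{n+1}(b-a)$. This is $(r_0r_1)^m$ for some $m$ with $|m| \ge 2^n$.

The Cayley graph of $D$ is a line whose edges are labeled alternately $r_0$ and
$r_1$. A path in it from $1$ to $(r_0r_1)^m$ crosses at least $|m|$ edges of
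each kind.
\qed

\section{A signature function for boundary links}
\label{signature}

Suppose that a closed oriented 3-manifold $M$ bounds a compact oriented
4-manifold $W$, and that a representation $\alpha: \pi_1 M \to U(2)$ extends
over $W$. The difference
$$
\rho(M,\alpha) = \sign_\alpha W - 2 \sign W
$$
between the twisted and untwisted signatures depends only on $M$ and the
conjugacy class of $\alpha$ \cite{APS}.

For a complex number $\omega$ of modulus one, define a representation
$\alpha_\omega : D \to U(2)$ by
$$
\alpha_\omega(r_a) =
\begin{pmatrix} 0 & \omega^a \\ \omega^{-a} & 0 \end{pmatrix} .
$$
It sends translation by $2m$ to the diagonal matrix with entries $\omega^m$ and
$\omega^{-m}$.

Now let $L$ be a two-component boundary link, with meridional epimorphism
$\theta$. The longitudes lie in the kernel of $\theta$, so $\theta$ is defined
on $\pi_1 M(L)$. Since $H_3(F)=0$, the manifold $M(L)$ bounds a 4-manifold over
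which $\theta$ extends. We set
$$
\rho_L(\omega) = \rho(M(L), \alpha_\omega \delta \theta).
$$

We use the following form of the Seifert matrix formula for these invariants,
due to Ko \cite{Ko} and Friedl \cite{Fr}. {\em If $\theta$ comes from disjoint
Seifert surfaces of total genus $g$, then there is a Hermitian $2g \times 2g$
matrix $H$ over $\ZZ[F]$, whose entries are integer combinations of words of
length at most two, such that $\rho(M(L),\alpha\theta) = \sign \alpha(H)$ for
every representation $\alpha: F \to U(2)$.} The matrix $H$ is the equivariant
intersection form of the exterior of the two surfaces after they have been
pushed into the 4-ball. If $z,z' \in \{x,y\}$ are the letters of the surfaces
containing two basis curves, then the corresponding entry is a combination of
$1$, $z$, $z'^{-1}$ and $zz'^{-1}$, with linking numbers as coefficients.

\begin{lemma}
\label{jumps}
If the components of $L$ bound disjoint Seifert surfaces of total genus $g$,
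then $\rho_L$ is locally constant on the complement of a set of at most $8g$
points of the unit circle.
\end{lemma}
{\bf Proof:}
The representation $\alpha_\omega\delta$ sends a word of length at most two to
a matrix with entries in $\{0,1,\omega,\omega^{-1}\}$. So $\rho_L(\omega)$ is
the signature of a Hermitian $4g \times 4g$ matrix whose entries are integer
combinations of $1$, $\omega$ and $\omega^{-1}$. Choose a minor of largest size
that does not vanish identically. It is a Laurent polynomial with exponents
between $-4g$ and $4g$, so it has at most $8g$ zeros on the circle. Away from
these the rank is constant, and the signature is therefore locally constant.
\qed

\medskip
The next lemma is the usual argument that representations of $p$-groups give
concordance invariants \cite{Le}, \cite{Fr}. A concordance need not admit a map
to $F$, and the price of this is a permutation of the roots of unity.

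\begin{lemma}
\label{concordance}
Let $L$ and $L'$ be concordant two-component boundary links. For each
$k \ge 1$ there is an odd integer $e$ such that
$\rho_{L'}(\omega^e) = \rho_L(\omega)$ whenever $\omega^{2^k} = 1$.
\end{lemma}
{\bf Proof:}
Let $\theta$ and $\theta'$ be the meridional epimorphisms. Surgery along the
concordance gives an integral homology cobordism $W$ from $M(L)$ to $M(L')$, in
which corresponding meridians are freely homotopic. Let $D_k$ be the quotient
of $D$ by the translation by $2^{k+1}$. It is a finite 2-group, and
$\alpha_\omega$ factors through it when $\omega^{2^k}=1$.

By Stallings' theorem \cite{St}, the inclusion of $M(L)$ in $W$ induces an
isomorphism on every lower central quotient of the fundamental group. So the
map $\pi_1 M(L) \to D_k$ given by $\delta\theta$ extends to
$\phi: \pi_1 W \to D_k$. The module $(\ZZ/2)[D_k]$ has a filtration with
trivial quotients, so $H_*(W,M(L);(\ZZ/2)[D_k]) = 0$. The relative homology of
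the finite covering defined by $\phi$ therefore vanishes over $\CC$, and with it
the relative homology twisted by $\alpha_\omega\phi$. Both signatures of $W$ are
zero, and
$$
\rho(M(L'),\alpha_\omega\phi) = \rho_L(\omega).
$$

By Lemma~\ref{factor}, the restriction of $\phi$ to $\pi_1 M(L')$ is
$\psi\theta'$ for some $\psi: F \to D_k$. Comparing meridians shows that
$\psi(x)$ is the image of some $r_a$ with $a$ even, and $\psi(y)$ is the image
of some $r_b$ with $b$ odd. Put $e = b-a$. The diagonal matrix with entries
$\omega^{-a}$ and $1$ conjugates $\alpha_\omega\psi$ to
$\alpha_{\omega^e}\delta$. So the left side above is $\rho_{L'}(\omega^e)$.
\qed

\begin{lemma}
\label{values}
If $\omega^{2^n} = 1$ then $\rho_{L_n}(\omega) = 0$. If $\omega^{2^n} = -1$
then $\rho_{L_n}(\omega) = \pm 4$.
\end{lemma}
{\bf Proof:}
This is an instance of the satellite formula for signatures \cite{Li}, which we
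check using the cobordism of \cite[\S2]{CHL}. Glue $M(U) \times [0,1]$ to
$M(J) \times [0,1]$ by identifying a tubular neighborhood of $B \times \{1\}$
with the surgery solid torus of $M(J) \times \{1\}$. This gives a cobordism $V$
from $M(U) \sqcup M(J)$ to $M(L_n)$, over which $\theta_n$ extends.

Put $\epsilon = \omega^{2^n} = \pm1$. By Lemma~\ref{translation}, our
representation sends $\mu$, which is homotopic to the core of the solid torus,
to $\epsilon I$. If $\epsilon=-1$, the solid torus has no twisted homology. If
$\epsilon = 1$, or with untwisted coefficients, its first homology injects into
that of $M(J)$. In each case the Mayer--Vietoris sequence shows that $H_2(V)$
comes from $\partial V$, so both signatures of $V$ vanish.

The manifold $M(U)$ bounds a 4-dimensional 1-handlebody with group $F$, and
contributes nothing. The manifold $M(J)$ contributes, up to sign, twice the
Levine--Tristram signature of $J$ at $\epsilon$. For the trefoil that signature
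is $0$ at $\epsilon=1$ and $\pm2$ at $\epsilon=-1$.
\qed

\section{The genus of disjoint surfaces spanning $L_n$}
\label{genus}

{\bf Proof of Theorem~\ref{lower}:}
The components of $U$ bound disjoint disks. Make them transverse to $B$, and
replace the meridian disks in which they meet a tubular neighborhood of $B$ by
parallel copies of a Seifert surface in $E(J)$. This gives disjoint Seifert
surfaces for $L_n$. The second component of $L_n$ is $U_2$, which is unknotted.
Once $U_2$ is deleted, $B$ slides off over the top of $U_1$, so the first
component is also unknotted. This proves (1).

Two parallel copies of a trefoil diagram have $12$ crossings, and three full
twists restore the zero framing. With the $4n$ crossings of $U$, this gives the
count in (2).

For (3), make $S_1$ and $S_2$ transverse to the torus $\partial E(J)$, and let
$\theta$ be the meridional homomorphism they determine. Let $\Gamma$ be the
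graph dual to $(S_1 \cup S_2) \cap E(J)$ in $E(J)$. It has a vertex for each
complementary region, and an edge for each component of the intersection. The
edges are directed by the transverse orientation, and labeled $x$ or $y$
according to the surface they come from.

The natural map $\pi_1 E(J) \to \pi_1\Gamma$ is onto, and up to conjugation the
restriction of $\theta$ is this map followed by reading labels. Since
$H_1(E(J))$ is generated by $\mu$, the free group $\pi_1\Gamma$ has rank at
most one. Its rank is not zero, because $\theta(\mu) \neq 1$ by
Corollary~\ref{letters}. So $\Gamma$ contains a unique cycle, and $\mu$ maps to
a loop homotopic to it. By Corollary~\ref{letters} again, this cycle has at
least $2^n$ edges with each label. Each $S_i$ therefore contains $2^n$ disjoint
connected subsurfaces that are properly embedded and nonseparating in $E(J)$.

We claim that no such subsurface $P$ is planar. The class of $P$ in
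$H_2(E(J),\partial E(J))$ is nonzero, so $\partial P$ represents a nonzero
multiple of the longitude of $J$. Every curve of $\partial P$ is then a
longitude or is inessential in the torus, and so is null-homotopic in the
surgery solid torus of $M(J)$. If $P$ were planar, capping it off there would
give a map $S^2 \to M(J)$ having intersection number one with a loop in $E(J)$.
But $M(J)$ is a torus bundle over the circle, so $\pi_2 M(J) = 0$. This proves
the claim. A surface containing $2^n$ disjoint nonplanar subsurfaces has genus
at least $2^n$, and (3) follows.

For (4), let $L'$ be concordant to $L_n$, with disjoint Seifert surfaces of
total genus $g$. Raising to an odd power permutes the $2^n$-th roots of unity,
and also permutes the primitive $2^{n+1}$-th roots of unity. By
Lemmas~\ref{concordance} and~\ref{values}, $\rho_{L'}$ is zero on the first set
and nonzero on the second. The two sets alternate around the circle and divide
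it into $2^{n+1}$ closed arcs, on none of which is $\rho_{L'}$ constant. Each
arc contains one of the exceptional points of Lemma~\ref{jumps}, and a point
lies in at most two arcs. Hence $8g \ge 2^n$.
\qed

\section{An upper bound for all two-component boundary links}
\label{bound}

Let $L$ be a two-component boundary link with a $c$-crossing diagram, and let
$\theta$ be its meridional epimorphism. After adding a curl to each component
we may assume that both components have undercrossings. The diagram then has
$c$ arcs, with Wirtinger generators $g_1,\dots,g_c$. Each crossing gives a
relation
\begin{equation}
\label{wirtinger}
g_k \, g_m = g_m \, g_l ,
\end{equation}
where $g_m$ is the overpass and $g_k,g_l$ are the two arcs that end there.
Number the arcs so that $g_1$ lies on the first component and $g_2$ on the
second.

Every element of $F$ has a unique normal form as an alternating product of
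nonzero powers of $x$ and $y$, called its {\em syllables}. Conjugate $\theta$ so
that $\theta(g_1) = x$. After a further conjugation by a power of $x$, we may
assume that the first and last syllables of $\theta(g_2)$ are powers of $y$. We
bound first the number of syllables in the words $\theta(g_k)$, and then their
exponents. The first step uses parabolic representations of the kind that Riley
\cite{Ri} studied for two-bridge knots.

\begin{lemma}
\label{syllables}
Each $\theta(g_k)$ has at most $16^c$ syllables.
\end{lemma}
{\bf Proof:}
In the Bass--Serre tree of $\langle x \rangle * \langle y \rangle$, the element
$\theta(g_k)$ fixes a single vertex $v_k$. Take any $g_i$ on the first
component and any $g_j$ on the second, and let $d$ be the distance from $v_i$ to
$v_j$. We will show that
$$
d \le 16^{c-2}.
$$
Every $v_k$ is then within $2 \cdot 16^{c-2}$ of $v_1 = \langle x \rangle$. So
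$\theta(g_k)$ is the conjugate of a generator by a word of at most
$2 \cdot 16^{c-2}$ syllables, and the lemma follows.

For $\tau \in \CC$, define $\gamma_\tau : F \to SL_2(\CC)$ by
$$
\gamma_\tau(x) = \begin{pmatrix} 1 & \tau \\ 0 & 1 \end{pmatrix}, \qquad
\gamma_\tau(y) = \begin{pmatrix} 1 & 0 \\ \tau & 1 \end{pmatrix},
$$
and put $Q(\tau) = \tr \gamma_\tau\theta(g_ig_j)$. The element $\theta(g_ig_j)$
is conjugate to a word $x\,u\,y\,u^{-1}$ in normal form, where $u$ has $d-1$
syllables. This word has $2d$ syllables, which alternate cyclically. So the
polynomial $Q$ has degree $2d$, its leading coefficient being the product of
the exponents.

Discard the relation (\ref{wirtinger}) at the crossing where the oriented arc
$g_i$ begins, and the one where $g_j$ begins. Read the other $c-2$ relations as
equations
\begin{equation}
\label{system}
X_k X_m - X_m X_l = 0
\end{equation}
in complex $2 \times 2$ matrices. We regard $X_i$ and $X_j$ as parameters and
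the other matrices as unknowns. This is a system of $4(c-2)$ equations of
degree at most two in $4(c-2)$ unknowns. By B\'ezout's theorem, for any fixed
values of the parameters it has at most $2^{4(c-2)} = 16^{c-2}$ solutions with
nonsingular Jacobian matrix.

For every $\tau$, the matrices $X_k = \gamma_\tau\theta(g_k)$ satisfy
(\ref{system}). Let $\Delta(\tau)$ be the Jacobian determinant there, taken with
respect to the unknowns. It is a polynomial in $\tau$. At $\tau=0$ all the
matrices are the identity, and the linearized equations are
$\dot X_k = \dot X_l$, with $\dot X_i = \dot X_j = 0$. Traveling once around
each component shows that every $\dot X_k$ vanishes. Hence $\Delta(0) \neq 0$,
and $\Delta$ has finitely many zeros.

Choose a number $\kappa \neq 2$ that is neither a critical value of $Q$ nor the
value of $Q$ at a zero of $\Delta$. The equation $Q(\tau)=\kappa$ has $2d$
distinct roots. For each root, $\gamma_\tau\theta(g_i)$ and
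$\gamma_\tau\theta(g_j)$ are unipotent and their product has trace
$\kappa \ne 2$, so they have no common eigenvector. Taking suitably scaled
eigenvectors as a basis, we conjugate $\gamma_\tau\theta$ to a representation
with
$$
X_i = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
X_j = \begin{pmatrix} 1 & 0 \\ \kappa-2 & 1 \end{pmatrix}.
$$
Simultaneous conjugation preserves the system and the nonsingularity of its
Jacobian. So each root gives a nonsingular solution, for one and the same
choice of parameters.

If two roots $\tau$ and $\tau'$ give the same solution, then $\gamma_\tau$ and
$\gamma_{\tau'}$ are conjugate, because $\theta$ is onto. Since
$\tr\gamma_\tau(xy) = 2+\tau^2$, this forces $\tau' = \pm\tau$. We have found at
least $d$ distinct nonsingular solutions, and so $d \le 16^{c-2}$.
\qed

\medskip
The second step adapts the linear algebra used to bound the exponent of
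periodicity of a word equation \cite{KP}. Lemma~\ref{factor} takes the place of
the minimality of the solution in that argument.

\begin{lemma}
\label{exponents}
Every syllable of $\theta(g_k)$ has exponent at most $9^c$ in absolute value.
\end{lemma}
{\bf Proof:}
For each crossing, add a generator equal to the two sides of
(\ref{wirtinger}). The link group now has a presentation with $2c$ relations of
the form $ab=h$, where $a$, $b$ and $h$ are generators. Let $\Lambda$ be the set
of absolute values of the exponents occurring in the images of the generators
under $\theta$. It contains $1$.

Given a function $f: \Lambda \to \ZZ$, extend it by $f(-s) = -f(s)$. Let $f_*w$
be the word obtained from a normal form $w$ by replacing each exponent $s$ with
$f(s)$. When the normal forms of $\theta(a)$ and $\theta(b)$ are multiplied,
some whole syllables cancel in pairs, and then at most one pair $z^s,z^t$ merges
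into a syllable $z^{s+t}$. So $f_*\theta(a) \, f_*\theta(b) = f_*\theta(h)$,
provided that $f$ satisfies the single equation
$$
f(s)+f(t) = f(s+t)
$$
if such a merger occurs. Consider these equations, at most $2c$ in number,
together with $f(1)=1$. The identity function is a solution. We claim that it
is the only rational solution.

Otherwise, adding a large multiple of a homogeneous solution gives an integer
solution $f$ that is not the identity and has no zero on $\Lambda$. Applying
$f_*$ to the images of the generators defines a homomorphism $\theta_f$ to $F$.
By Lemma~\ref{factor}, $\theta_f = \psi\theta$ for an endomorphism $\psi$ of
$F$. Evaluating at $g_1$ shows that $\psi(x)=x$. Evaluating at $g_2$ shows that
$\psi(y)$ is conjugate to $y$. Write
$$
\psi(y) = x^{r} \, v \, y \, v^{-1} x^{-r},
$$
where $v$ either is empty or begins with a power of $y$ and ends with a power of
$x$. The normal form of $\psi\theta(g_2)$ is obtained from that of
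$\theta(g_2)$ by replacing each syllable $y^s$ with $v y^s v^{-1}$, and then
conjugating by $x^r$. Nothing cancels or merges in this process. But
$\theta_f(g_2)$ has the same number of syllables as $\theta(g_2)$, since $f$ has
no zeros. So $v$ is empty and $r=0$. Then $\theta_f = \theta$, and uniqueness of
normal forms shows that $f$ is the identity. This contradiction proves the
claim.

Now select $|\Lambda|$ independent equations, which must include $f(1)=1$, and
apply Cramer's rule. Each element of $\Lambda$ is bounded by the absolute value
of a minor formed from at most $2c$ homogeneous equations. The absolute values
of the coefficients in each equation sum to at most $3$, so this minor is at
most $3^{2c}$ in absolute value.
\qed

\medskip
{\bf Proof of Theorem~\ref{upper}:}
We first fix a triangulation. Given any two-component diagram, realize the link
on the cubic lattice, in a box whose side is polynomial in $c$, so that it
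projects onto the diagram. Refine the lattice, remove a regular neighborhood of
the link made of cubes, subdivide into tetrahedra, and cone off the boundary of
the box. In polynomial time this produces a triangulation of $E(L)$, with
boundary tori $T_1,T_2$ and with meridians $m_i \subset T_i$ marked as cycles of
edges. An edge loop of polynomial length passes under the link polynomially many
times, so it is a word of polynomial length in the Wirtinger generators.

Call a normal surface a {\em witness} if it has exactly two components $N_1$ and
$N_2$, both orientable, and if $\partial N_i$ lies in $T_i$ and meets $m_i$ in
an odd number of points. The rest of the proof has three steps.

First, a witness yields disjoint Seifert surfaces. Orient $N_i$. Working in a
thin collar of $T_i$, cap off the inessential boundary curves with disks,
innermost first. Then join adjacent curves of opposite orientation by annuli,
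for as long as any remain. The surface stays connected, its Euler characteristic
does not decrease, and its boundary now consists of $r$ coherently oriented
parallel curves. Suppose that each has intersection number $s$ with $m_i$. Then
$rs$ is odd, so the surface is nonseparating. A connected nonseparating surface
is dual to a primitive class in $H^1(E(L))$. This class takes the values $rs$
and $0$ on the two meridians, which form a basis of $H_1(E(L))$. Hence
$rs = \pm1$, and the surface extends across the solid torus to a Seifert
surface. The two Seifert surfaces are disjoint, and their total genus is bounded
by a constant times the number of normal disks in the witness.

Second, a boundary link has a witness with $2^{O(c)}$ normal disks. By
Lemmas~\ref{syllables} and~\ref{exponents}, every $\theta(g_k)$ has length at
most $144^c$. Choose a maximal tree in the 1-skeleton that contains maximal
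trees of $T_1$ and $T_2$. Label each oriented edge with the image under $\theta$
of the loop it determines. The labels have length $2^{O(c)}$, and their product
around each triangle is trivial.

The labels on $T_1$ commute with the image $u x u^{-1}$ of $m_1$, where $u$ can
be taken of length $2^{O(c)}$. They are therefore powers of $uxu^{-1}$. At every
vertex of $T_1$, multiply the incoming labels on the right by $u$ and the
outgoing labels on the left by $u^{-1}$. Treat $T_2$ in the same way. The labels
on $T_1$ are now powers of $x$, and those on $T_2$ are powers of $y$. The
triangle relations and the bound on lengths still hold.

The labels place the four vertices of each tetrahedron at four vertices of the
Cayley tree of $F$, uniquely up to translation. Each edge of the Cayley tree
that separates these four points determines a normal triangle or quadrilateral,
with a letter $x$ or $y$ and a transverse orientation. The partitions given by
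the edges of a tree are nested, so these disks can be taken disjoint, meeting
each edge of the tetrahedron in the order of the letters of its reduced label.
They match across faces, and form a two-sided normal surface
$N_x \sqcup N_y$ with $2^{O(c)}$ disks. The boundary of $N_x$ lies in $T_1$ and
has intersection number one with $m_1$, so some component $N_1$ of $N_x$ meets
$m_1$ an odd number of times. Choose $N_2 \subset N_y$ likewise. Then
$N_1 \cup N_2$ is a witness. Together with the first step, this proves the bound
on the genus.

Third, a witness can be checked in polynomial time. Its normal coordinates,
written in binary, have polynomial size, and the matching and quadrilateral
conditions are verified directly. The weighted orbit counting algorithm of Agol,
Hass and Thurston \cite{AHT} finds the number of components of a normal surface,
and their normal coordinates, in time polynomial in the number of tetrahedra and
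the logarithm of the weight; see also the account in \cite{La}. We use it to
check that there are two components. We check that doubling the coordinates
gives four components, which means that both are orientable. The conditions on
$\partial N_i$ are read from the coordinates of the components. By the first two
steps, such a certificate exists exactly when $L$ is a boundary link.
\qed

\medskip
\noindent
{\bf Remarks:}
\begin{enumerate}
\item The link $L_n$ can be drawn as a pair of polygons with $O(n)$ edges. Each
polygon alone bounds an oriented surface made of $O(n^2)$ triangles \cite{HL}.
By Theorem~\ref{lower}, disjoint oriented surfaces need exponentially many
triangles, whatever their topology.

\item Adding split unknots to $L_n$ gives the lower bound of
Theorem~\ref{lower}(3) for links with any larger number of components. We have
proved Theorem~\ref{upper} only for two. With three or more components the
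meridional epimorphism is no longer unique up to conjugation, and our argument
does not select a short one.

\item The bases of the exponentials in the two theorems are far apart, and we
have not determined the true growth rate. The links $L_n$ are satellites, and we
have not shown that the lower bound can be attained by hyperbolic links.
\end{enumerate}

\end{document}
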